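# Between-Arm Balancing for Round Sections of Polynomials: Polynomial Bounds in the Gromov–Milman Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov and Milman conjectured that a real form of even degree $d$ in sufficiently many variables is exactly a multiple of $|x|^d$ on some $k$-dimensional subspace. Dol'nikov and Karasev proved this by a topological argument that gives no explicit bound on the number of variables. We show that the number is polynomial in $k$ for every degree, with an explicit exponent of size $d^{\log_2 d+O(1)}$. The proof has a parallel in covariate balancing in causal inference. We weight coordinates within disjoint arms and require the arms to agree with one another, without prescribing their common value. This relaxed problem is feasible for every polynomial, and each solution doubles the order to which the polynomial is rotation invariant. An infinitesimal version of the relaxation shows that the exact order of growth for quartics is $k^3$. For even $d\ge 6$ we do not reach the conjectured exponent $d$. We apply the results to isometrically Euclidean subspaces of $L_p$ and to marginals of high-dimensional distributions.

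*Keywords:* Dvoretzky's theorem, Gromov–Milman conjecture, balancing weights, Borsuk–Ulam theorem, designs

## 1 Introduction

Dvoretzky's theorem states that every norm on a space of large dimension is nearly Euclidean on some $k$-dimensional subspace (Dvoretzky, 1961). For polynomials one can ask for exact equality. Given an even degree $d$, let $n(d,k)$ be the least $n$ such that every form of degree $d$ on $\mathbb R^n$ is a multiple of $|x|^d$ on some $k$-dimensional subspace. The conjecture of Gromov and Milman asserts that $n(d,k)$ is finite and, in its quantitative form, that order $k^d$ variables suffice (Milman, 1988).

Explicit bounds are known in special cases. Quadratic forms are handled by the spectral theorem, and the case $k=2$ by the circle action on a plane (Milman, 1988; Makeev, 1990). The diagonal form $\sum_i y_i^d$ is handled by cubature formulas (Milman, 1988; Lyubich and Vaserstein, 1993). In odd degree the analogous statement is that the form vanishes on a subspace (Birch, 1957), and there the sign symmetry gives good bounds. Dol'nikov and Karasev (2011) proved that $n(d,k)$ is always finite. Their proof uses a qualitative Borsuk–Ulam theorem for nonabelian $2$-groups.

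Earlier results therefore either 1) give explicit bounds for special degrees, dimensions or forms; or 2) cover the general case without a bound. To our knowledge, it has been open whether $n(d,k)$ is polynomial in $k$, even for $d=4$. We prove that
$$
n(d,k)\le k^{e(d)},\qquad e(d)=(12d+4)(d+1)^{\lfloor\log_2 d\rfloor+1}, \tag{1}
$$
together with a version for systems of polynomials. We also prove that $n(4,k)$ has order exactly $k^3$, which settles the quantitative conjecture in its first open degree. Both proofs have a parallel in a principle of Barnard, Huling and Wolfson (2025): when groups cannot all be balanced to a fixed target, keep the target for the few quantities that need it and balance the rest only between groups. We borrow their language of balancing but use none of their theorems.

Section 2 fixes notation and reviews balancing weights and the topological methods we draw on. Section 3 introduces the relaxed balancing problem and describes what a solution achieves. The dimension bounds are stated in Section 4, and the construction is summarized in Section 5. Section 6 gives two applications, and Section 7 describes what remains open. All proofs are in the supplement.

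## 2 Methodological background

### 2.1 Notation and round sections

Throughout, $k\ge2$ and $|\cdot|$ is the Euclidean norm. An *isometry* is a linear map that preserves this norm, and need not be surjective. Let $\mathcal P_d(\mathbb R^n)$ be the space of real forms of degree $d$, which has dimension $\binom{n+d-1}{d}$.

A polynomial is *round* on a subspace if its restriction is invariant under the rotations of that subspace. Since $SO(k)$ is transitive on spheres, a round form of degree $j$ on $\mathbb R^k$ equals $c|x|^j$, with $c=0$ when $j$ is odd. Let $n_m(d,k)$ be the least $n$ such that any $m$ polynomials of degree at most $d$ on $\mathbb R^n$ are round on a common $k$-dimensional subspace. The property persists for larger $n$ by restriction, and $n(d,k)\le n_1(d,k)$.

The constant $c$ cannot be fixed at its natural target, the average of the form over the unit sphere of $\mathbb R^n$. For even $d$ the form $y_1^d$ has a positive average. However, it has a nontrivial zero in every plane, so $c=0$ on all of its round sections, whatever the value of $n$.

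### 2.2 Review of balancing weights and the topological approach

Direct balancing weights make the weighted means of given covariate functions in each treatment arm equal to their population means. Nonnegative weights of this kind may not exist. Barnard et al. (2025) split the functions into two sets. The first is matched to the population, while the second is only required to have equal means across arms. The common value of the second set is uncontrolled, but it cancels from the treatment contrast when it enters each arm in the same way.

Dol'nikov and Karasev (2011) first find a subspace on which the form is invariant under a finite $2$-group of signed permutations. They then use averaging to find a smaller subspace on which all such invariants are round. The first step relies on a Borsuk–Ulam theorem for general $p$-groups (see Bartsch, 1992), and this is where the bound is lost. For elementary abelian groups, by contrast, there is a linear bound due to Özaydin (1987) and Volovikov (1996).

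**Lemma 1.** *Let $\Gamma=(\mathbb Z/2)^r$ act cellularly on a nonempty, $(D-1)$-connected finite cell complex $X$. Let $W$ be a real representation of $\Gamma$ of dimension at most $D$ with no nonzero fixed vector. Then every continuous equivariant map $X\to W$ has a zero.*

## 3 A between-arm balancing approach

We approach roundness in stages. Consider a polynomial $F$ whose variables are divided into blocks, each a vector in $\mathbb R^k$.

**Definition (Roundness to order $a$).** *The polynomial $F$ is round to order $a$ if, for every block and every $j<a$, the part of $F$ that is homogeneous of degree $j$ in that block is invariant under rotations of that block.*

Every polynomial is round to order $1$. A polynomial of degree at most $d$ in a single block is round once it is round to an order greater than $d$.

Let $F_1,\dots,F_m$ have blocks $y_{b,i}$, where $b=1,\dots,R$ and $i=1,\dots,L$. We regard $b$ as a stratum and $i$ as a unit within it. Each stratum has $N$ arms, indexed by an elementary abelian $2$-group $G$ of order $N$. Give unit $(b,i)$ a weight $w_{b,i,s}$ in arm $s\in G$, and introduce a variable $z_{b,s}\in\mathbb R^k$ for each arm. For any polynomial $F$ in the $y_{b,i}$, let $F^w(z)$ be the result of the substitution
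$$
y_{b,i}=\sum_{s\in G}\sqrt{w_{b,i,s}}\;z_{b,s}. \tag{2}
$$
The group $\Gamma=G^R$ shifts the arms of each stratum separately, by $(\gamma z)_{b,s}=z_{b,s-\gamma_b}$. We seek weights such that
$$
w_{b,i,s}\ge0,\qquad w_{b,i,s}\,w_{b,i,s'}=0\quad\text{for } s\ne s', \tag{3a}
$$
$$
\sum_{i,s}w_{b,i,s}=1,\qquad b=1,\dots,R, \tag{3b}
$$
$$
F_j^w(\gamma z)=F_j^w(z)\quad\text{for all } z \text{ and } \gamma\in\Gamma,\qquad j=1,\dots,m. \tag{3c}
$$
Constraint (3a) places each unit in at most one arm. Constraint (3b) is the only one with a prescribed target, and it will make the final substitution an isometry. Constraint (3c) balances the polynomials between arms and leaves their common values free.

### 3.1 Feasibility considerations

Problem (3) is feasible once the number of units per stratum reaches the number of coefficients being balanced. No assumption on the polynomials is needed.

**Proposition 2.** *Suppose $F_1,\dots,F_m$ have degree at most $d$ and*
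$$
L\ge m\binom{kNR+d}{d}.
$$
*Then Problem (3) has a solution $w$. If the $F_j$ are round to order $a$ in the blocks $y_{b,i}$, then the $F_j^w$ are round to order $a$ in the blocks $z_{b,s}$.*

#### 3.1.1 Connections to other methods

The weights satisfying (3a) and (3b) in one stratum form the join that is used in proofs of the topological version of Tverberg's theorem (Tverberg, 1966; Özaydin, 1987; Volovikov, 1996). For quadratic forms, Knill, Laflamme and Viola (2000) used disjointly supported weights with a free common value to construct quantum codes.

Our combination of a topological step with an averaging step follows Dol'nikov and Karasev (2011). The difference is that we alternate the two steps and only use an elementary abelian group. This is possible because (3c) is an identity of polynomials, so what it achieves holds for all weights chosen at later stages. Some use of the polynomial structure is necessary: the statement is false in general for a continuous field of polynomials over the Grassmannian (Burago, Ivanov and Tabachnikov, 2010; Dol'nikov and Karasev, 2011).

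### 3.2 Interpretation of the balanced polynomials

The common value in (3c) need not be round. To remove its non-round part, we rotate each arm differently. Call $(U_s)_{s\in G}$ in $SO(k)$ a *design of strength $d$* if
$$
\frac1N\sum_{s\in G}\psi(U_sx)=\int_{SO(k)}\psi(Ux)\,dU \tag{4}
$$
for all $x\in\mathbb R^k$ and all polynomials $\psi$ of degree at most $d$, where $dU$ is Haar probability measure. Designs exist by Seymour and Zaslavsky (1984), and Kane (2015) bounded their size. We need only the following crude version of Kane's bound, which we prove by his method for completeness.

**Lemma 3.** *A design of strength $d\ge 1$ with exactly $N$ elements, counted with repetition, exists for every $N\ge2\binom{k^2+d}{d}^4$.*

Now set $z_{b,s}=U_sx_b$. A term that fails to be rotation invariant in just one arm of a stratum occurs identically in every arm, by (3c). Its copies therefore sum to a round polynomial, by (4). A term that fails to be invariant in two arms may survive, but it has degree at least $a$ in each of them. This gives our main step.

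**Theorem 4.** *Let $F_1,\dots,F_m$ have degree at most $d$ and be round to order $a$. Let $w$ solve Problem (3), and let $(U_s)_{s\in G}$ be a design of strength $d$. Then*
$$
(Sx)_{b,i}=\sum_{s\in G}\sqrt{w_{b,i,s}}\;U_sx_b \tag{5}
$$
*defines an isometry $S:(\mathbb R^k)^R\to(\mathbb R^k)^{RL}$, and each $F_j\circ S$ is round to order $2a$ in the blocks $x_1,\dots,x_R$.*

### 3.3 A related balancing problem

In low degree it is more efficient to relax the constraints infinitesimally. The arms are now perturbations of a candidate solution. Their first-order effects are each fixed at zero, while their second-order effects only need to cancel across arms.

**Lemma 5.** *Let $\Phi:E\to E'$ be a polynomial map between finite-dimensional real vector spaces with $\Phi(0)=0$. Suppose that for every $v\in E$ there are $h_1,\dots,h_r\in E$, not all zero, with*
$$
D\Phi_v(h_i)=0\quad(i=1,\dots,r),\qquad \sum_{i=1}^rD^2\Phi_v(h_i,h_i)=0. \tag{6}
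$$
*Then $\Phi(v)=0$ for some $v\ne0$.*

We do not claim this type of argument as new. Beraldo (2026) minimizes a squared norm of the same kind to prove Lang's conjecture on nonreal function fields, and second-order criteria for zeros of quadratic maps are older (Agrachev and Sachkov, 2004). We use the lemma to lower the degree by two.

**Proposition 6.** *Let $d\ge4$, $K\ge2$ and $n>\binom{K+d-2}{d-1}$. For every $f\in\mathcal P_d(\mathbb R^n)$ there are an isometry $V:\mathbb R^K\to\mathbb R^n$ and a form $g$ of degree $d-2$ such that $f(Vx)=|x|^2g(x)$.*

## 4 Asymptotic growth of the required dimension

Each use of Proposition 2 and Theorem 4 doubles the order of roundness at a polynomial cost in the number of blocks. Only $\lfloor\log_2d\rfloor+1$ rounds are needed.

**Theorem 7.** *Let $d,m\ge1$, $k\ge2$ and $\ell=\lfloor\log_2d\rfloor+1$. Then*
$$
n_m(d,k)\le\left(m\,k^{12d+4}\right)^{(d+1)^{\ell}}.
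$$

Taking $m=1$ gives (1). For fixed $d$, the bound is polynomial jointly in $k$ and $m$. A standard dimension count shows that polynomial growth is unavoidable.

**Proposition 8.** *For even $d\ge 2$,*
$$
n(d,k)\ge k+\frac1k\left\{\binom{k+d-1}{d}-1\right\}>\frac{k^{d-1}}{d!}.
$$

Proposition 6 gives a second upper bound, which is better when $d$ is small.

**Theorem 9.** *We have $n(2,k)\le2k-1$ and, for even $d\ge4$,*
$$
n(d,k)\le1+\binom{n(d-2,k)+d-2}{d-1}.
$$
*Consequently $n(d,k)=O_d\big(k^{(d-1)!!}\big)$, where $(d-1)!!=1\cdot3\cdots(d-1)$.*

The bound for $d=2$ is classical. Because it is linear in $k$, the next step of the recursion loses only a constant factor.

**Corollary 9.1.** *For every $k\ge2$,*
$$
\frac{k^3}{24}<n(4,k)\le\frac{4k^3-k}{3}+1.
$$

The resulting exponents of $k$ are as follows.

| Degree | Lower bound | Upper bound |
|---|---|---|
| $4$ | $3$ | $3$ |
| $6$ | $5$ | $15$ |
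| $8$ | $7$ | $105$ |
| large even $d$ | $d-1$ | $d^{\log_2d+O(1)}$ |

## 5 Implementation details

Algorithm 1 collects the steps behind Theorem 7. The block counts are computed backward from the single block required at the end. The weights are obtained from a topological existence theorem, so we make no claim about running time.

**Algorithm 1.** Constructing a common round subspace.

1. **Inputs:** polynomials $f_1,\dots,f_m$ of degree at most $d$ on $\mathbb R^n$, and $k\ge2$.
2. Let $N$ be the least power of two with $N\ge2\binom{k^2+d}{d}^4$. Choose a design of strength $d$ and size $N$.
3. Set $\ell=\lfloor\log_2d\rfloor+1$, $R_0=1$ and $R_{t+1}=mR_t\binom{kNR_t+d}{d}$.
4. Provided $n\ge kR_\ell$, let $V:(\mathbb R^k)^{R_\ell}\to\mathbb R^n$ be any isometry.
5. For $t=\ell-1,\dots,0$, solve Problem (3) for the polynomials $f_j\circ V$ with $R=R_t$ and $L=R_{t+1}/R_t$. Replace $V$ by $V\circ S$, with $S$ given by (5).
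6. **Output:** the image of $V:\mathbb R^k\to\mathbb R^n$.

## 6 Two illustrative applications

### 6.1 Isometrically Euclidean subspaces of $L_p$

Let $\kappa_p(n)$ be the largest $k$ such that every $n$-dimensional subspace of a real $L_p$ space contains a $k$-dimensional subspace isometric to Euclidean space. When $p$ is an even integer, the $p$th power of the norm is a form, and our bounds give an isometric Dvoretzky theorem of power type.

**Proposition 10.** *For even $p\ge4$, with $e(p)$ as in (1),*
$$
\lfloor n^{1/e(p)}\rfloor\le\kappa_p(n)<(p!\,n)^{1/(p-1)}.
$$
*For $p=4$,*
$$
\big\lfloor(3n/4)^{1/3}\big\rfloor\le\kappa_4(n)<(24n)^{1/3}.
$$

For comparison, every $n$-dimensional subspace of $L_4$ has $(1+\varepsilon)$-Euclidean subspaces of dimension at least $c(\varepsilon)n^{1/2}$ (Figiel, Lindenstrauss and Milman, 1977). Requiring an exact isometry thus lowers the exponent from $1/2$ to exactly $1/3$.

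### 6.2 Marginals with exactly spherical moments

Low-dimensional marginals of high-dimensional distributions are often approximately spherical (Diaconis and Freedman, 1984; Klartag, 2010). Theorem 7 gives an exact statement for any fixed number of moments. It applies to several distributions at once, such as the covariate distributions of several treatment groups.

**Proposition 11.** *Let $X_1,\dots,X_m$ be random vectors in $\mathbb R^n$ with finite moments of order $d$, and let $n$ be at least the bound in Theorem 7. Then there is an isometry $V:\mathbb R^k\to\mathbb R^n$ such that each $V^{T}X_j$ has the same moments up to order $d$ as some rotation-invariant distribution.*

## 7 Discussion

We have shown that the number of variables in the Gromov–Milman theorem is polynomial in the dimension of the section, and that it has order $k^3$ for quartics. In both arguments, most constraints are imposed between arms and not against a target. This makes the constraints feasible for every polynomial, and summing over the arms removes the effect of the uncontrolled common value.

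The conjectured bound $O_d(k^d)$ remains open for even $d\ge6$. Our loss arises because each round imposes a polynomial identity on the whole space used by later rounds. Reaching an exponent linear in $d$ appears to require solving the rounds simultaneously. The first open case is $d=6$, where the exponent lies between $5$ and $15$. It would also be useful to determine the growth of $n(d,k)$ in $d$ for fixed $k\ge3$, where (1) gives only $\exp\big(d^{\log_2d+O(1)}\big)$.

---

# Supplementary Materials

## S1 Technical results and proofs

We use two elementary facts throughout. First, rotating a block preserves the degree in every block. Hence, if $F$ is round to order $a$, each multihomogeneous component of $F$ is rotation invariant in every block in which its degree is less than $a$. Second, a polynomial that is homogeneous of degree $j$ and rotation invariant in a block $y$ equals $|y|^j$ times its value at $y=e_1$, the first coordinate vector.

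### S1.1 Lemma 1

*Proof.* We recall the standard argument. The case $W=0$ is trivial, so let $1\le q=\dim W\le D$. The representation $W$ is a sum of $q$ nontrivial characters. The top Stiefel–Whitney class of $E\Gamma\times_\Gamma W\to B\Gamma$ is therefore a product of $q$ nonzero linear forms in the polynomial ring $H^*(B\Gamma;\mathbb F_2)$, and is nonzero.

The fibration $E\Gamma\times_\Gamma X\to B\Gamma$ has a $(D-1)$-connected fiber, so it induces an injection on mod $2$ cohomology in degrees at most $D$. The pulled-back bundle thus has a nonzero top class and no nowhere-vanishing section. An equivariant map $X\to W$ without zeros would give such a section. ∎

### S1.2 Proposition 2

*Proof.* Let $X$ be the set of weights satisfying (3a) and (3b). For one stratum, these weights form the join of $L$ copies of the discrete set $G$, which is $(L-2)$-connected. The space $X$ is a product of $R$ such joins and is also $(L-2)$-connected. The group $\Gamma$ acts on it by $(\gamma w)_{b,i,s}=w_{b,i,s-\gamma_b}$.

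Let $P$ be the space of polynomials of degree at most $d$ in the $kNR$ coordinates of $z$, with the action $(\gamma H)(z)=H(\gamma^{-1}z)$. The right side of (2) is unchanged when $(w,z)$ is replaced by $(\gamma w,\gamma z)$. Hence $F^{\gamma w}=\gamma F^w$, and $w\mapsto F^w$ is a continuous equivariant map $X\to P$.

Let $P^\Gamma$ be the subspace of invariant polynomials and put $W=(P/P^\Gamma)^m$. Since $\Gamma$ is finite, $W$ has no nonzero fixed vector. Since constants are invariant,
$$
\dim W\le m\left\{\binom{kNR+d}{d}-1\right\}\le L-1.
$$
By Lemma 1 with $D=L-1$, the map $w\mapsto(F_j^w\bmod P^\Gamma)_{j\le m}$ has a zero. This zero satisfies (3c).

For the second claim, fix $w$. By (3a), we can write (2) as $y_{b,i}=t_{b,i}\,z_{b,s(b,i)}$ with $t_{b,i}\ge0$, choosing $s(b,i)$ arbitrarily when $t_{b,i}=0$. Consider a multihomogeneous component of $F_j$ with degree $\beta_{b,i}$ in $y_{b,i}$. After substitution it is homogeneous in $z_{b,s}$ of degree
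$$
\sum_{i:\ s(b,i)=s}\beta_{b,i}.
$$
If this sum is less than $a$, so is each summand. The component is then invariant under rotation of each corresponding $y_{b,i}$, and hence under rotation of $z_{b,s}$. Summing over components proves the claim. ∎

### S1.3 Lemma 3

*Proof.* Let $\mathcal H$ be the space of functions on $SO(k)$ that have Haar mean zero and are polynomials of degree at most $d$ in the matrix entries. Its dimension $M$ satisfies $1\le M\le\binom{k^2+d}{d}-1$. Let the coordinates of $\phi:SO(k)\to\mathbb R^M$ be an orthonormal basis of $\mathcal H$. The function $U\mapsto\psi(Ux)$ in (4) has degree at most $d$ in $U$, so it suffices to find $U_1,\dots,U_N$ with $\sum_s\phi(U_s)=0$.

*A ball in the convex hull.* Left translations act orthogonally on $\mathcal H$, so $|\phi|^2$ is constant, and integration shows that it equals $M$. For a unit vector $\lambda$, the function $h=\langle\lambda,\phi\rangle$ has mean $0$ and second moment $1$, and $|h|\le\sqrt M$. With $\mu=\max h$,
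$$
0\le\int(\mu-h)(h+\sqrt M)\,dU=\mu\sqrt M-1.
$$
The convex hull of $\phi(SO(k))$ therefore contains the ball of radius $M^{-1/2}$ about the origin.

A regular simplex inscribed in this ball contains the concentric closed ball $B$ of radius $M^{-3/2}$. By Carathéodory's theorem, each vertex of the simplex is a convex combination of $M+1$ points of $\phi(SO(k))$. Using barycentric coordinates, we obtain $Q=(M+1)^2$ rotations $p_1,\dots,p_Q$ and continuous functions $\omega_l\ge0$ on $B$ such that
$$
\sum_l\omega_l(v)=1,\qquad\sum_l\omega_l(v)\phi(p_l)=v.
$$

*Continuous rounding.* Choose a continuous path $\pi:[1,Q]\to SO(k)$ with $\pi(l)=p_l$. Put $\sigma_0=0$, $\sigma_l=N(\omega_1+\dots+\omega_l)$ and $\chi(t)=\min\{1,\max\{0,t\}\}$. For $s=1,\dots,N$ define
$$
U_s(v)=\pi\Big(1+\sum_{l=1}^{Q-1}\chi\big(s-\sigma_l(v)\big)\Big),
$$
which is continuous in $v$.

Let $p(t)=p_l$ for $\sigma_{l-1}<t\le\sigma_l$, so that $\int_0^N\phi(p(t))\,dt=Nv$. If the interval $(s-1,s)$ contains no $\sigma_l$, then it lies in one interval $(\sigma_{l-1},\sigma_l]$, and $U_s(v)=p_l=p(t)$ on it. At most $Q-1$ values of $s$ fail this condition. Hence
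$$
\Big|v-\frac1N\sum_s\phi(U_s(v))\Big|\le\frac{2Q\sqrt M}{N}\le M^{-3/2},
$$
where the last inequality uses $N\ge2(M+1)^4$.

Thus $v\mapsto v-N^{-1}\sum_s\phi(U_s(v))$ maps $B$ continuously into itself. By Brouwer's theorem it has a fixed point, at which $\sum_s\phi(U_s(v))=0$. ∎

### S1.4 Theorem 4

*Proof.* By (3a), each sum in (5) has at most one nonzero term. By (3b),
$$
|Sx|^2=\sum_{b,i,s}w_{b,i,s}|x_b|^2=|x|^2,
$$
so $S$ is an isometry.

Let $F$ be one of the polynomials and put $H=F^w$. Then $H$ is $\Gamma$-invariant by (3c). It is round to order $a$ by the second part of the proof of Proposition 2, which used only (3a). The polynomial $F\circ S$ is obtained from $H$ by setting $z_{b,s}=U_sx_b$.

Fix a stratum $b$ and an integer $j<2a$. Write $z'$ for the variables of all other strata. For a vector $\alpha=(\alpha_s)_{s\in G}$ of nonnegative integers, let $H_\alpha$ be the part of $H$ with degree $\alpha_s$ in $z_{b,s}$ for every $s$. The part of $F\circ S$ of degree $j$ in $x_b$ is
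$$
\sum_{\alpha:\ \sum_s\alpha_s=j}H_\alpha\big((U_sx_b)_{s\in G};z'\big), \tag{S1}
$$
where the values substituted for $z'$ do not involve $x_b$. We must show that (S1) is rotation invariant in $x_b$. Since $j<2a$, each $\alpha$ in the sum has at most one entry that is at least $a$.

*No entry is at least $a$.* Then $H_\alpha$ is $\prod_s|z_{b,s}|^{\alpha_s}$ times a polynomial in $z'$. Its contribution to (S1) is $|x_b|^j$ times that polynomial, which is rotation invariant in $x_b$.

*Exactly one entry is at least $a$.* Call its index $s_0$. Then
$$
H_\alpha=\psi_\alpha(z_{b,s_0};z')\prod_{s\ne s_0}|z_{b,s}|^{\alpha_s},
$$
where $\psi_\alpha(u;z')$ is the value of $H_\alpha$ at $z_{b,s_0}=u$ and $z_{b,s}=e_1$ for $s\ne s_0$. This polynomial has degree at most $d$ in $u$.

Let $\gamma\in G$ act on stratum $b$ alone, so that it fixes $z'$, and put $(\gamma\alpha)_s=\alpha_{s-\gamma}$. Comparing multidegrees in $H(\gamma z)=H(z)$ gives $H_{\gamma\alpha}(\gamma z)=H_\alpha(z)$, and therefore $\psi_{\gamma\alpha}=\psi_\alpha$. The large entry of $\gamma\alpha$ has index $s_0+\gamma$, so the $N$ shifts of $\alpha$ are distinct. Their total contribution to (S1) is
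$$
|x_b|^{j-\alpha_{s_0}}\sum_{\gamma\in G}\psi_\alpha(U_{s_0+\gamma}x_b;z')
=N|x_b|^{j-\alpha_{s_0}}\int_{SO(k)}\psi_\alpha(Ux_b;z')\,dU,
$$
by (4). This is rotation invariant in $x_b$.

The multidegrees of the second kind are partitioned into such orbits, so (S1) is rotation invariant. Since $b$ and $j<2a$ were arbitrary, $F\circ S$ is round to order $2a$. ∎

### S1.5 Lemma 5

*Proof.* Fix Euclidean norms on $E$ and $E'$, and suppose that $\Phi$ has no zero on the unit sphere. Choose $T>0$ such that $T|\Phi|^2>1$ on the sphere, and put $J(v)=T|\Phi(v)|^2-|v|^2$. Then $J(0)=0$ and $J>0$ on the sphere. The minimum of $J$ over the closed unit ball is therefore attained at an interior point $v$. For every $h\in E$,
$$
0\le\tfrac12D^2J_v(h,h)=T|D\Phi_v(h)|^2+T\big\langle\Phi(v),D^2\Phi_v(h,h)\big\rangle-|h|^2.
$$
Summing over the directions in (6) gives $0\le-\sum_i|h_i|^2$, a contradiction. ∎

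### S1.6 Proposition 6

*Proof.* Let $E$ be the space of linear maps $V:\mathbb R^K\to\mathbb R^n$. For a form in $x\in\mathbb R^K$, let square brackets denote its class modulo multiples of $|x|^2$. Define the polynomial map
$$
\Phi(V)=\big([\,|Vx|^2\,],\ [\,f(Vx)\,]\big),
$$
which satisfies $\Phi(0)=0$.

Given $V$, impose the following homogeneous linear conditions on $u\in\mathbb R^n$:
$$
V^Tu=0,\qquad[\,(\partial_uf)(Vx)\,]=0. \tag{S2}
$$
Their number is
$$
K+\binom{K+d-2}{d-1}-\binom{K+d-4}{d-3}\le\binom{K+d-2}{d-1}<n,
$$
where the first inequality uses $d\ge4$. Hence (S2) has a solution $u\ne0$.

Define $h_i\in E$ by $h_i(x)=x_iu$ for $i=1,\dots,K$. By (S2),
$$
D\Phi_V(h_i)=\big([\,2x_i\langle u,Vx\rangle\,],\ [\,x_i(\partial_uf)(Vx)\,]\big)=0.
$$
Furthermore,
$$
\sum_iD^2\Phi_V(h_i,h_i)=\big([\,2|u|^2|x|^2\,],\ [\,|x|^2(\partial_u^2f)(Vx)\,]\big)=0.
$$
Lemma 5 gives $V\ne0$ with $\Phi(V)=0$. Thus $|Vx|^2=c|x|^2$ for some $c>0$, and $|x|^2$ divides $f(Vx)$. Since $f$ is homogeneous, the isometry $V/\sqrt c$ has the required property. ∎

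### S1.7 Theorem 7

*Proof.* Use the notation of Algorithm 1 and suppose $n\ge kR_\ell$. The design in step 2 exists by Lemma 3. After step 4, the polynomials $f_j\circ V$ are round to order $1$ in $R_\ell$ blocks. In each round of step 5 we have $L=m\binom{kNR+d}{d}$, so Problem (3) is feasible by Proposition 2. By Theorem 4, the order of roundness doubles and $V$ remains an isometry. The degrees remain at most $d$.

After $\ell$ rounds there is one block, and the order is $2^\ell>d$. Every $f_j\circ V$ is then round, so $n_m(d,k)\le kR_\ell$.

It remains to bound $R_\ell$. Since $\binom{v+d}{d}\le(v+1)^d$ for every positive integer $v$,
$$
R_{t+1}\le m(2kN)^dR_t^{\,d+1}.
$$
Induction gives $R_t\le\{m(2kN)^d\}^{((d+1)^t-1)/d}$, and hence
$$
kR_\ell\le(2kNm)^{(d+1)^\ell}.
$$
For $k\ge2$ we have $\binom{k^2+d}{d}\le(k^2+1)^d\le k^{3d}$. The choice of $N$ then gives $N<4k^{12d}$, so that $2kN<8k^{12d+1}\le k^{12d+4}$. ∎

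### S1.8 Proposition 8

*Proof.* Let $n=n(d,k)$ and $C=\binom{k+d-1}{d}$. For a $k$-dimensional subspace $\Lambda\subset\mathbb R^n$, restriction maps $\mathcal P_d(\mathbb R^n)$ onto $\mathcal P_d(\Lambda)$, in which the round forms make up a line. The pairs $(\Lambda,f)$ with $f$ round on $\Lambda$ therefore form a vector bundle over the Grassmannian, with total dimension
$$
k(n-k)+\dim\mathcal P_d(\mathbb R^n)-(C-1).
$$
Its smooth projection to $\mathcal P_d(\mathbb R^n)$ is surjective by the choice of $n$. A smooth image of a manifold of smaller dimension has measure zero, so $k(n-k)\ge C-1$. The second inequality follows from $C\ge k^d/d!$ and $k>1/k$. ∎

### S1.9 Theorem 9 and Corollary 9.1

*Proof.* Let $q$ be a quadratic form on $\mathbb R^{2k-1}$ with eigenvalues $\lambda_1\le\dots\le\lambda_{2k-1}$ and orthonormal eigenvectors $v_1,\dots,v_{2k-1}$. For each $i<k$, the plane spanned by $v_i$ and $v_{2k-i}$ contains a unit vector at which $q=\lambda_k$. These $k-1$ vectors and $v_k$ are mutually orthogonal, both for the inner product and for $q$. So $q$ is round on their span, and $n(2,k)\le2k-1$.

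For even $d\ge4$, apply Proposition 6 with $K=n(d-2,k)$ to obtain $f(Vx)=|x|^2g(x)$. The form $g$ is round on some $k$-dimensional subspace $\Lambda\subset\mathbb R^K$, and then $f$ is round on $V\Lambda$. This proves the recursion, and the exponent $(d-1)!!$ follows by induction.

For $d=4$ we obtain
$$
n(4,k)\le1+\binom{2k+1}{3}=1+\frac{4k^3-k}{3}.
$$
The lower bound in the corollary is Proposition 8. ∎

### S1.10 Proposition 10

*Proof.* Identify an $n$-dimensional subspace of $L_p$ with $\mathbb R^n$ by choosing a basis. Then $f(y)=\|y\|_p^p$ is a positive definite form of degree $p$, and any subspace on which it is round is isometrically Euclidean. The lower bounds are trivial when they are at most $1$. Otherwise the first follows from (1). The second follows from Corollary 9.1, because every integer $n\ge4k^3/3$ is strictly greater than the integer $(4k^3-k)/3$.

For the upper bound, suppose $k\le n$ and $k^{p-1}\ge p!\,n$, which forces $k\ge2$. Consider the triples $(\Lambda,q,f)$ in which $\Lambda$ is a $k$-dimensional subspace, $q$ is a positive definite quadratic form on $\Lambda$, and $f\in\mathcal P_p(\mathbb R^n)$ restricts to $q^{p/2}$. They form a manifold of dimension
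$$
\dim\mathcal P_p(\mathbb R^n)+k(n-k)+\frac{k(k+1)}2-\binom{k+p-1}{p}.
$$
This is less than $\dim\mathcal P_p(\mathbb R^n)$, since
$$
\binom{k+p-1}{p}\ge\frac{k^p}{p!}\ge kn>k(n-k)+\frac{k(k+1)}2.
$$
The forms $f$ that occur in such triples therefore have measure zero.

The $p$th powers of linear forms span $\mathcal P_p(\mathbb R^n)$, so the convex cone of their finite sums has nonempty interior. Choose $f=\sum_i\langle\theta_i,\cdot\rangle^p$ in this interior and outside the null set. Then $f$ is positive definite: if $f(y)=0$ with $y\ne0$, the form $f-\varepsilon\langle y,\cdot\rangle^p$ would lie outside the cone for every $\varepsilon>0$. Hence $f^{1/p}$ is the norm of an $n$-dimensional subspace of a finite-dimensional $\ell_p$ space. By the choice of $f$, this subspace has no isometrically Euclidean subspace of dimension $k$. ∎

### S1.11 Proposition 11

*Proof.* Apply Theorem 7 to the polynomials
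$$
f_j(y)=\sum_{r=1}^dE\langle y,X_j\rangle^r,\qquad j=1,\dots,m,
$$
and let $V$ be an isometry onto a common round subspace. The homogeneous parts of a round polynomial are round. Thus $x\mapsto E\langle x,V^TX_j\rangle^r$ is rotation invariant for every $r\le d$.

These forms determine all moments of $V^TX_j$ up to order $d$. The moments therefore equal those of $UV^TX_j$, where $U$ is Haar distributed on $SO(k)$ and independent of $X_j$. The distribution of $UV^TX_j$ is rotation invariant. ∎
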